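\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\clo}{\mathrm{S}^1}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\stat}[2]{\par\bigskip\noindent{\bf #1} {\em #2}\par\bigskip}
\newcommand{\claim}[2]{\par\bigskip\noindent{\bf Claim #1.} #2\par\smallskip}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\fin}{\hfill$\square$\par\bigskip}

\begin{document}

\title{No Borel condition characterizes the groups of\\ $C^1$ diffeomorphisms of the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Local indicability is necessary, but not sufficient, for a
finitely generated group to act faithfully by $C^1$ diffeomorphisms of the closed
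interval. We show that no Borel condition can take its place. The groups admitting such
an action form a complete analytic subset of the space of marked groups, even among
bi-orderable solvable groups. The same holds for the half-closed interval, the open
interval and the circle. For the closed interval and the circle, it holds in every class
$C^r$, $1\le r\le\infty$. We also show that it is a $\Sigma^1_1$-complete problem to
decide whether a given element of a finitely presented group acts non-trivially in some
$C^1$ action on the closed interval.

\medskip

\noindent{\bf MSC-class:} 37C85, 37E05, 20F60, 03E15, 20F10.

\section*{Introduction}

A countable group acts faithfully by orientation-preserving homeomorphisms of an
interval exactly when it is left-orderable. What should replace left-orderability for
differentiable actions? A first answer came from Thurston \cite{Th}: every non-trivial
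finitely generated subgroup of $\Diff^1_+([0,1[)$ maps onto $\Z$, that is, this group is
{\em locally indicable}. Navas \cite{Na} proved that this is not enough, the group
$\mathbb{F}_2\ltimes\Z^2$ being a counterexample. He also singled out the problem of
finding an algebraic condition that is both necessary and sufficient.

There has been progress on both sides of this problem. Besides the dynamical obstructions
of Calegari \cite{Ca}, we now know that certain solvable groups \cite{BMNR}, certain
groups of piecewise projective homeomorphisms \cite{BLT}, and the free product of
Thompson's group $F$ with $\Z$ \cite{KKR} have no faithful $C^1$ action on $[0,1]$. On
the other hand, such an action exists for finitely generated groups that are residually
torsion-free nilpotent \cite{FF}, or left-orderable of subexponential growth
\cite{KMST}. The Baumslag--Solitar groups that admit one were recently determined in
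\cite{GR}. In higher regularity, Kim and Koberda \cite{KK} showed that different classes
$C^r$ have different finitely generated subgroups.

We prove that the general problem has no solution, in the following precise sense. A
{\em marked group} is a quotient of a free group $\mathbb{F}_k$ of finite rank. Its
kernel is a point of $\{0,1\}^{\mathbb{F}_k}$, and in this way the marked groups form a
Polish space $\mathcal{G}$. Any property that can be written using quantifiers over
elements, finite subsets and integers, together with countable conjunctions and
disjunctions, defines a Borel subset of $\mathcal{G}$. This includes left-orderability,
local indicability, residual nilpotence, amenability and conditions on growth (compare
\cite{BK}). An {\em analytic} set is a projection of a Borel set. It is {\em complete}
if every analytic set is its preimage under a Borel map, and in that case it is not Borel.

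\stat{Theorem A.}{Let $X$ be $[0,1]$, $[0,1[$, $]0,1[$ or $\clo$. The finitely generated
groups that embed into $\Diff^1_+(X)$ form a complete analytic subset of $\mathcal{G}$.
More precisely, there is a Borel family of bi-or\-der\-able solvable groups $G_K$, indexed
by the compact sets $K\subset[1,2]$, such that $G_K$ embeds into $\Diff^1_+(X)$ if and
only if $K$ contains a transcendental number.}

On compact manifolds, asking for more regularity does not help.

\stat{Theorem B.}{There is a Borel family of three-generated, bi-orderable, solvable
groups $H_K$ of derived length at most three with the following properties.

$(i)$ If $K$ contains a transcendental number, then $H_K$ embeds into
$\Diff^\infty_+([0,1])$ and $H_K\wr\Z$ embeds into $\Diff^\infty_+(\clo)$.

$(ii)$ Otherwise, $H_K$ does not embed into $\Diff^1_+([0,1])$ and $H_K\wr\Z$ does not
embed into $\Diff^1_+(\clo)$.

\noindent Consequently, for $X=[0,1]$ or $\clo$ and every $1\le r\le\infty$, the finitely
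generated groups that embed into $\Diff^r_+(X)$ form a complete analytic set.}

The derived length cannot be lowered, since there are only countably many finitely
generated metabelian groups \cite{Hall}. Theorem B shows that the failure of the converse
to Thurston's theorem is shared by every Borel necessary condition.

\stat{Corollary.}{Every Borel class of marked groups containing the finitely generated
subgroups of $\Diff^\infty_+([0,1])$ contains a bi-orderable solvable group that does not
embed into $\Diff^1_+([0,1])$. In particular, embeddability into $\Diff^1_+([0,1])$ is
not characterized by any countable, or even Borel, list of forbidden subgroups.}

One may still hope to understand finitely presented groups. Here many known obstructions
take the same form: finitely many relations force a certain element to be trivial. For
instance, Thurston's theorem says that a presentation with finite abelianization kills
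all of its generators. For homeomorphisms, the true statements of this form can be listed
by an algorithm, by compactness of the space of left-invariant total preorders on a free
group. For $C^1$ diffeomorphisms, they are as complicated as their definition allows.

\stat{Theorem C.}{The following problem is $\Sigma^1_1$-complete: given a finitely
presented group $\Gamma$ and an element $b\in\Gamma$, is there an action of $\Gamma$ by
orientation-preserving $C^1$ diffeomorphisms of $[0,1]$ in which $b$ acts non-trivially?}

Thus the set of these obstructions is not recursively enumerable, nor even arithmetical.
No sound, recursively axiomatized theory proves all of them.

\medskip

The main external tool is a theorem of Bonatti, Monteverde, Navas and Rivas \cite{BMNR},
which builds on \cite{CC,GL}: the relation $aba^{-1}=b^2$ forces a fixed point of $a$
with derivative exactly $2$. Hyperbolic fixed points were used as an obstruction in
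\cite{BMNR,BLT}. We use them to store information. Our groups are built from a ring of
rational functions, in the manner of Hall's abelian-by-metabelian groups \cite{Hall}, and
a $C^1$ action evaluates these functions at a real number. Continuity of the derivative
then says that a prescribed sequence of functions tends to $1$ at that number. For
Theorem C, the same mechanism encodes Harel's recurring tiling problem \cite{Ha}. The
actions themselves come from familiar devices: flattening at the endpoints \cite{Ts},
commuting copies of decreasing size along an orbit \cite{KK}, and lexicographic actions
of $\Z^2$ \cite{Pi,FF}. An earlier natural example of a non-Borel class of marked groups
is that of elementary amenable groups \cite{WW}.

Our method leaves several questions open. It does not cover groups of germs or
real-analytic actions, nor the smoothability of a {\em given} action. Moreover, Theorem C
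concerns a single element, and we do not know the complexity of the existence of a
{\em faithful} action for finitely presented groups.

Throughout, all maps preserve orientation, and $\supp(g)$ denotes the open set of points
moved by $g$.

\section{Existence of actions by diffeomorphisms}\label{existence}

Let $\tau$ be an indeterminate. We call a sequence $y=(y_k)_{k\in\Z}$ in $\Q(\tau)$
{\em admissible} if
$$y_k=1 \mbox{ for } k<0,\qquad y_0=2,\qquad y_1=\tau,$$
and, for $k\ge2$, the function $y_k$ has no real pole and is $\ge1$ on $\R$. Let
$R\subset\Q(\tau)$ be the ring generated by the elements $y_k^{\pm1}$, and let
$N=\bigoplus_{n\in\Z}R$. Write $\Z\wr\Z=\langle a,t\rangle$, where the elements
$a_k=t^{-k}at^k$ commute. This group acts on $N$ by
$$(a\cdot v)_n=y_nv_n,\qquad (t\cdot v)_n=v_{n-1},$$
so that $(a_k\cdot v)_n=y_{n+k}v_n$. We define
$$H(y)=N\rtimes(\Z\wr\Z).$$
For $r\in R$, let $b_r\in N$ have coordinate $r$ at $n=0$ and zero elsewhere, and let
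$b=b_1$. Then
\begin{equation}\label{rel}
b_rb_{r'}=b_{r+r'},\qquad a_kb_ra_k^{-1}=b_{y_kr},\qquad
\mbox{and in particular}\quad aba^{-1}=b^2.
\end{equation}

Since $R$ is additively generated by the monomials in the $y_k^{\pm1}$, the group $H(y)$
is generated by $a,b,t$. It is solvable of derived length at most three. It is also
bi-orderable. Indeed, order $R$ by evaluation at a positive transcendental number, so
that all the $y_k$ are positive, and order $N$ by the sign of the last nonzero
coordinate. This order is invariant under $\Z\wr\Z$, which is itself bi-orderable.

To make $H(y)$ act, we first put the affine group $\mathrm{Aff}_+(\R)$ on a compact
interval. Let $\xi:\,]0,1[\,\to\R$ be a $C^\infty$ diffeomorphism equal to
$-\exp(e^{1/x})$ near $0$ and to $\exp(e^{1/(1-x)})$ near $1$. The generators of the
translations and the homotheties pull back to the vector fields $1/D\xi$ and $\xi/D\xi$.
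Near $0$ we have $\xi/D\xi=-x^2e^{-1/x}$, and the situation near $1$ is symmetric. Hence
both fields extend by zero to $C^\infty$ vector fields on $\R$. Their flows give a
homomorphism
$$\Theta:\mathrm{Aff}_+(\R)\to\Diff^\infty_+(\R),$$
where $\Theta(\gamma)$ equals $\xi^{-1}\gamma\,\xi$ on $]0,1[$ and the identity
elsewhere. The point $\Theta(\gamma)(x)$ depends smoothly on $(\gamma,x)$.

\claim{1}{Suppose that $\theta>0$ is transcendental and that $y_k(\theta)\to1$ as
$k\to+\infty$. Then $H(y)$ acts faithfully by $C^1$ diffeomorphisms of $[0,1]$, all equal
to the identity on a common neighborhood of the endpoints. If
$2^{mk}(y_k(\theta)-1)\to0$ for every $m$, the action is of class $C^\infty$.}

\pf Let $\lambda_k=y_k(\theta)>0$. The group $H(y)$ acts on $\Z\times\R$ by
$$t(n,\zeta)=(n+1,\zeta),\qquad a(n,\zeta)=(n,\lambda_n\zeta),\qquad
v(n,\zeta)=(n,\zeta+v_n(\theta))\quad(v\in N).$$
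This action is faithful. Indeed, an element of the kernel has the form
$v\prod a_k^{m_k}$. If some $m_k$ is nonzero and $j$ is the largest such index, then this
element has slope $2^{m_j}\ne1$ on the line $n=-j$. So all the $m_k$ vanish, and then
$v=0$ because $\theta$ is transcendental.

Choose $f\in\Diff^\infty_+([0,1])$ that is the identity near the endpoints, fixes $1/4$
and $3/4$, satisfies $f(x)>x$ between these two points, and is affine of slope $1/2$ near
$3/4$. Let $\psi_0$ be the increasing affine map from $[0,1]$ onto $[1/2,f(1/2)]$. Put
$\psi_n=f^n\psi_0$ and $I_n=\psi_n([0,1])$. We identify $(n,\zeta)$ with
$\psi_n(\xi^{-1}(\zeta))$. We let $t$ act as $f$, and we let $a$ and the elements of $N$
be the identity off the intervals $I_n$. This gives a faithful action by homeomorphisms,
in which $t$ and $b$ are smooth.

It remains to examine $a$ near $3/4$, since it is the identity on $I_n$ for $n<0$. On
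$I_n$ it is the conjugate of $\Theta(\zeta\mapsto\lambda_n\zeta)$ by $\psi_n$. For a
fixed large $n_0$ and all $n\ge n_0$, the map $\psi_n$ is $\psi_{n_0}$ followed by an
affine map of slope $2^{n_0-n}$. Hence, for every $j\ge0$ there is a constant $C_j$ such
that
$$\sup_{I_n}|D^j(a-\id)|\le C_j\,2^{(j-1)n}\,|\lambda_n-1|\qquad(n\ge n_0).$$
The cases $j\le1$ show that $a$ is a $C^1$ diffeomorphism. Under the stronger hypothesis,
all the derivatives of $a-\id$ tend to zero at $3/4$, so that $a$ is $C^\infty$. \fin

In the situation of Claim 1, the groups $H(y)\wr\Z$ and $(H(y)\wr\Z)^3$ have faithful
actions of the same kind. For the first, add a smooth diffeomorphism $s$, equal to the
identity near the endpoints, whose powers move the support of $H(y)$ to pairwise disjoint
intervals. For the second, put three copies of this action side by side. Being trivial
near the endpoints, all of these give faithful actions on $[0,1[$, $]0,1[$ and $\clo$ as
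well.

\section{Preparation arguments: rigidity of multipliers}\label{rigidity}

We call a fixed point $p$ of $g$ {\em hyperbolic} if $Dg(p)\ne1$.

\claim{2}{Let $g\in\Diff^1_+([0,1])$. For every $\varepsilon>0$, only finitely many fixed
points $p$ of $g$ satisfy $|\log Dg(p)|\ge\varepsilon$. If $h\in\Diff^1_+([0,1])$
commutes with $g$, then $h$ fixes every hyperbolic fixed point of $g$.}

\pf The set in question is closed and discrete, hence finite. The increasing map $h$
permutes it, and therefore fixes it pointwise. \fin

We will use the following case of the main results of \cite{BMNR}.

\stat{Theorem (Bonatti--Monteverde--Navas--Rivas).}{Let $a,b\in\Diff^1_+([0,1])$ satisfy
$aba^{-1}=b^2$, and let $I$ be a component of $\supp(b)$. Then $a(I)=I$, and there is a
homeomorphism from $I$ onto $\R$ conjugating $b$ to $\zeta\mapsto\zeta+1$ and $a$ to
$\zeta\mapsto2\zeta$. Moreover, $Da(p)=2$ at the fixed point $p$ of $a$ in $I$.}

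In \cite{BMNR}, the action is assumed to be non-Abelian and to have no interior global
fixed point. The statement above follows by restricting to the closure of the component
of $\supp(a)\cup\supp(b)$ that contains $I$.

\claim{3}{Consider an action of $H(y)$ by $C^1$ diffeomorphisms of $[0,1]$ in which
$b\ne\id$. Then there is a real number $\theta>0$ such that $y_k(\theta)\to1$. If the
action is faithful, then $\theta$ can be taken to be transcendental.}

\pf Each component of $\supp(b)$ contains a fixed point of $a$ with derivative $2$. By
Claim 2, there are only finitely many components. Fix one of them, $I$, and use on it the
coordinate $\zeta$ given by the theorem, so that $p$ corresponds to $\zeta=0$.

Each $b_r$ commutes with $b$. Hence it permutes the finitely many components of
$\supp(b)$, and so preserves each of them. On $I$, it commutes with the translations
$a^{-j}ba^j:\zeta\mapsto\zeta+2^{-j}$, and is therefore itself a translation, say by
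$\varphi(r)$. The map $\varphi:R\to\R$ is additive, $\varphi(1)=1$, and its image is
dense.

Each $a_k$ commutes with $a$, so it fixes $p$ by Claim 2. It also normalizes the group
$\{b_r:r\in R\}$, and $I$ is a component of the set of points moved by this group. Thus
$a_k(I)=I$. By (\ref{rel}), in the coordinate $\zeta$ we have
$$a_k(\varphi(r))=a_kb_r(0)=b_{y_kr}a_k(0)=\varphi(y_kr).$$
So the increasing homeomorphism $a_k$ is additive on a dense subgroup of $\R$. It is then
a homothety, of ratio $\lambda_k=\varphi(y_k)>0$, and
$\varphi(y_kr)=\varphi(y_k)\varphi(r)$ for all $r$. Since the $y_k^{\pm1}$ generate $R$,
the map $\varphi$ is a ring homomorphism.

Next we check that $Da_k(p)=\lambda_k$. If $\lambda_k^m\le2^j$, with $m>0$ and $j\in\Z$,
then $a^{-j}a_k^m$ is a homothety of ratio at most $1$. Its derivative at $p$ is then at
most $1$, that is, $Da_k(p)^m\le2^j$. The same holds with the inequalities reversed,
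which proves the assertion.

Since $a_k=t^{-k}at^k$, it follows that
$$a(t^k(p))=t^k(p)\qquad\mbox{and}\qquad Da(t^k(p))=\lambda_k\qquad\mbox{for all }k\in\Z.$$
As $\lambda_{-1}=1\ne\lambda_0$, the map $t$ does not fix $p$. Thus the points $t^k(p)$
are distinct, and Claim 2 gives $\lambda_k\to1$.

Let $\theta=\varphi(\tau)=\lambda_1>0$. For $k\ge2$, write $y_k=P/Q$ with
$P,Q\in\Z[\tau]$ and $Q$ without real zeros. Applying $\varphi$ to $Qy_k=P$, we get
$\lambda_k=y_k(\theta)$. This proves the first statement.

For the second, recall that the $a_k$ preserve $\supp(b)$. Every $b_r$ is a product of
conjugates of $b^{\pm1}$ by elements of $\langle a_k:k\in\Z\rangle$, so
$\supp(b_r)\subset\supp(b)$. Let $\varphi_1,\ldots,\varphi_m$ be the homomorphisms
attached to the components of $\supp(b)$. If the action is faithful, then
$\bigcap_i\ker\varphi_i=0$. Since $R$ is an integral domain, a finite intersection of
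nonzero ideals is nonzero. Hence some $\varphi_i$ is injective, and $\varphi_i(\tau)$ is
transcendental. \fin

Claims 1 and 3 give an exact criterion: {\em the group $H(y)$ embeds into
$\Diff^1_+([0,1])$ if and only if $y_k(\theta)\to1$ for some positive transcendental
number $\theta$.}

\section{Proofs of Theorems A and B}

We use a classical theorem of Hurewicz (see \cite[\S 27.B]{Ke}). {\em If $E$ is a
countable dense subset of $[1,2]$, then the compact sets that are not contained in $E$
form a complete analytic subset of the space of compact subsets of $[1,2]$.} We take $E$
to be the set of algebraic numbers in $[1,2]$.

The set of marked groups that embed into $\Diff^r_+(X)$ is analytic. Indeed, it is the
projection of the Borel set of pairs formed by a marked group and a tuple of $C^r$
diffeomorphisms satisfying exactly the same relations. So the assertions on completeness
in Theorems A and B follow from those on the families $G_K$ and $H_K$.

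\subsection{The case of the closed interval}\label{closed}

Let $(q_j,r_j)_{j\ge1}$ be a sequence of pairs of rational numbers with $r_j>0$, in which
every such pair occurs infinitely often. For a compact set $K\subset[1,2]$, put
$$u_j=1+\left(\frac{2r_j^2}{r_j^2+(\tau-q_j)^2}\right)^{j^2}\quad
\mbox{if } K\cap[q_j-2r_j,q_j+2r_j]=\emptyset,$$
and $u_j=1$ otherwise. If $\theta\in K$, then $0\le u_j(\theta)-1\le(2/5)^{j^2}$ for all
$j$. If $\theta\notin K$, there is a pair $(q,r)$ such that $|\theta-q|\le r$ and
$[q-2r,q+2r]$ misses $K$. Then $u_j(\theta)\ge2$ for infinitely many $j$. Hence
\begin{equation}\label{u}
u_j(\theta)\to1\iff\theta\in K.
\end{equation}

Next, let $P_1,P_2,\ldots$ be the nonzero elements of $\Z[\tau]$. Let $w_1,w_2,\ldots$
list the functions
$$1+\frac{1}{m\,(1+nP_m(\tau)^2)},$$
with one term for each pair of positive integers $(m,n)$. If $\theta$ is transcendental
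and $\varepsilon>0$, such a function can exceed $1+\varepsilon$ at $\theta$ only when
$m\le1/\varepsilon$ and $n\le1/(\varepsilon P_m(\theta)^2)$. This leaves finitely many
pairs. If instead $P_m(\theta)=0$, then infinitely many terms take the value $1+1/m$.
Hence
\begin{equation}\label{w}
w_j(\theta)\to1\iff\theta\mbox{ is transcendental.}
\end{equation}

We consider two admissible sequences. The first, $y$, is given by $y_{j+1}=u_j$ for
$j\ge1$. The second, $y'$, is given by $y'_{2j}=u_j$ and $y'_{2j+1}=w_j$ for $j\ge1$. We
set
$$H_K=H(y),\qquad H'_K=H(y'),\qquad G_K=(H'_K\wr\Z)^3.$$
These groups are solvable and bi-orderable. They depend on $K$ in a Borel way, because
the triviality of a given word in their generators depends on only finitely many of the
$u_j$, and each $u_j$ is determined by an open condition on $K$.

If $K$ contains a transcendental number, then Claim 1 and the paragraph after it give all
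the embeddings announced in Theorems A and B. The smoothness required in Theorem B comes
from the bound $(2/5)^{j^2}$.

{\em From now on, assume that $K$ contains only algebraic numbers.} By (\ref{u}) and
Claim 3, the group $H_K$ does not embed into $\Diff^1_+([0,1])$. By (\ref{u}) and
(\ref{w}), there is no real $\theta$ at all for which $y'_k(\theta)\to1$. So the first
part of Claim 3 yields a stronger conclusion for $H'_K$:
\begin{equation}\label{kill}
\mbox{$b$ acts trivially in every $C^1$ action of $H'_K$ on a compact interval.}
\end{equation}
This settles both theorems for the closed interval.

The Corollary follows as well. Given a Borel class as in its statement, the set of those
$K$ for which $H_K$ belongs to the class is Borel, and it contains every $K$ having a
transcendental point. By Hurewicz's theorem it must contain some other $K$. Finally,
containing no subgroup from a given Borel list is a Borel condition.

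\subsection{The case of the open interval}

To apply (\ref{kill}), we need invariant compact intervals. We will find them for a
commutator subgroup, so we first move our group into one.

\claim{4}{If $H=H(y)$ and $L=H\wr\Z$, then $[L,L]$ contains a copy of $H$.}

\pf Let $s$ generate the factor $\Z$. The exponent sums of $a$ and $t$ define
homomorphisms $\alpha,\beta:H\to\Z$. Put
$$\iota(h)=h\,(sas^{-1})^{-\alpha(h)}\,(s^2ts^{-2})^{-\beta(h)}.$$
The three factors lie in different commuting copies of $H$, so $\iota$ is an injective
homomorphism. The elements $\iota(a)$, $\iota(t)$ and $\iota(b)=aba^{-1}b^{-1}$ are
commutators in $L$. \fin

\claim{5}{Let $L_1,L_2,L_3$ be pairwise commuting, finitely generated, solvable groups of
homeomorphisms of $\R$. Then for some $i$, the set of global fixed points of $[L_i,L_i]$
is unbounded in both directions.}

\pf It suffices to show that at most one index fails at $+\infty$, since by symmetry at
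most one then fails at $-\infty$. Suppose that the index $1$ fails at $+\infty$. Then the
set of points moved by $L_1$ has a component $J$ that is unbounded from above, and $L_2$
preserves $J$.

Let $F$ be the pointwise maximum of a finite symmetric generating set of $L_1$. It is a
homeomorphism of $J$, it satisfies $F(x)>x$ on $J$, and it commutes with $L_2$. So $L_2$
acts on the circle $J/\langle F\rangle$. Being amenable, it preserves a probability
measure there. This lifts to a Radon measure $\mu$ on $J$, invariant under $L_2$ and $F$.
The translation number associated to $\mu$ is a homomorphism $L_2\to\R$ whose kernel
fixes the support of $\mu$ pointwise \cite[\S 2.2.5]{book}. This support is
$F$-invariant, hence unbounded from above. So the index $2$ does not fail at $+\infty$,
and the same argument applies to the index $3$. \fin

Suppose that $G_K$ acts faithfully by $C^1$ diffeomorphisms of $]0,1[$, which we identify
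with $\R$. Apply Claim 5 to the three factors of $G_K$. By Claim 4, we obtain a copy of
$H'_K$ that preserves the members of an exhaustion of $\R$ by compact intervals. By
(\ref{kill}), its element $b$ is the identity on each of them, which is a contradiction.

Since $\Diff^1_+([0,1[)$ embeds into $\Diff^1_+(]0,1[)$, this also settles the case of
the half-closed interval.

\subsection{The case of the circle}

Let $H$ be either $H_K$ or $H'_K$, and suppose that $L=H\wr\Z$ acts faithfully by $C^1$
diffeomorphisms of $\clo$. Being solvable, $L$ preserves a probability measure. The
rotation number is then a homomorphism on $L$, whose kernel fixes the support of this
measure pointwise \cite[\S 2.2]{book}. By Claim 4, a copy of $H$ has a global fixed
point. Cutting the circle at this point, we embed $H$ into $\Diff^1_+([0,1])$, contrary
to \S\ref{closed}. So neither $H_K\wr\Z$ nor $G_K$ embeds into $\Diff^1_+(\clo)$. This
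completes the proofs of Theorems A and B.

\section{Finitely presented groups}

The problem in Theorem C is in $\Sigma^1_1$. Indeed, a finite tuple of $C^1$
diffeomorphisms can be coded by a sequence of rational polynomial approximations, and the
required equalities and inequalities are arithmetical in the code.

For the lower bound we use tilings. Let $\N=\{0,1,\ldots\}$, and let $e_1,e_2$ be the
standard basis of $\Z^2$. A {\em tile system} consists of a finite set $\mathcal{T}$ of
tiles, one of which is distinguished, and two relations saying which tiles may be placed
to the right of, and above, which others. A tiling of $\N^2$ is {\em recurrent} if the
distinguished tile occurs infinitely often in its bottom row. Harel \cite{Ha} proved that
{\em the existence of a recurrent tiling is a $\Sigma^1_1$-complete problem}. We will
compute from a tile system a finitely presented group $\Gamma$ and an element $b$, which
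can act non-trivially exactly when a recurrent tiling exists.

\subsection{The presentation}

We first mark the bottom row. Let $\Sigma=\mathcal{T}\times\{0,1\}$, and call an element
of $\Sigma$ {\em low} if its second coordinate is $1$. A pair $(\sigma,\sigma')$ is
{\em $1$-allowed} if the tile of $\sigma'$ may be placed to the right of that of
$\sigma$, and their second coordinates agree. It is {\em $2$-allowed} if the tile of
$\sigma'$ may be placed above that of $\sigma$, and $\sigma'$ is not low. Put
$\kappa(\sigma)=2$ if $\sigma$ is low and its tile is the distinguished one, and
$\kappa(\sigma)=1$ otherwise. A recurrent tiling is then the same as a map
$q\mapsto\sigma_q$ from $\N^2$ to $\Sigma$ such that:

\smallskip

\noindent -- the element $\sigma_0$ is low,

\noindent -- the pair $(\sigma_q,\sigma_{q+e_i})$ is $i$-allowed for all $q$ and $i=1,2$,

\noindent -- one has $\kappa(\sigma_{ne_1})=2$ for infinitely many $n$.

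\smallskip

The generators of $\Gamma$ are $t_1,t_2,a,b$, and two elements $z_\sigma,c_\sigma$ for
each $\sigma\in\Sigma$. We write $z=\prod z_\sigma$ and $c=\prod c_\sigma$, in some fixed
order, and $g^{(i)}=t_i^{-1}gt_i$. The relations are $t_1t_2=t_2t_1$, $aba^{-1}=b^2$, and
the following, for $i=1,2$ and $\sigma,\sigma'\in\Sigma$.

\begin{itemize}
\item[(R1)] $z$ commutes with $z_\sigma$ and with $z_\sigma^{(i)}$.
\item[(R2)] $c_\sigma$ commutes with $z_{\sigma'}$ if $\sigma'\ne\sigma$, and with
$z_{\sigma'}^{(i)}$ if $(\sigma,\sigma')$ is not $i$-allowed.
\item[(R3)] $z$ commutes with $c^{-1}c^{(i)}$.
\item[(R4)] $c_\sigma$ commutes with $z^{-1}(z^{(2)})^2$. If $\sigma$ is low, it also
commutes with $z^{-1}(z^{(1)})^{\kappa(\sigma)}$.
\item[(R5)] $a$ commutes with $z$, with $b^{-1}c$, and with $c_\sigma$ if $\sigma$ is not
low.
\item[(R6)] $b$ commutes with $a^{-1}z$ and with $a^{(1)}$.
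\end{itemize}

\subsection{From an action to a tiling}

\claim{6}{If $\Gamma$ acts by $C^1$ diffeomorphisms of $[0,1]$ with $b\ne\id$, then there
is a recurrent tiling.}

\pf We use Claim 2 repeatedly, in two forms. If $g$ and $h$ commute and $g$ has a
hyperbolic fixed point, then $h$ fixes this point. Equivalently, if $g$ fixes a point
that $h$ moves, then $g$ has derivative $1$ there.

By the theorem quoted in \S\ref{rigidity}, there is a point $p$ such that $a(p)=p$,
$Da(p)=2$ and $b(p)\ne p$. For $q=(q_1,q_2)$, put $p_q=t_1^{q_1}t_2^{q_2}(p)$. Note that
$g^{(i)}$ fixes $p_q$ if and only if $g$ fixes $p_{q+e_i}$, and the derivatives at these
points then agree. Call $q$ {\em active} if
$$z(p_q)=p_q,\qquad x(q):=\log Dz(p_q)>0,\qquad c(p_q)\ne p_q.$$

Let $q$ be active. By (R1), all the maps $z_\sigma$ and $z_\sigma^{(i)}$ fix $p_q$. Since
$z$ is the product of the $z_\sigma$, the point $p_q$ is hyperbolic for one of them, say
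$z_{\sigma_q}$. By (R2), every $c_\sigma$ with $\sigma\ne\sigma_q$ fixes $p_q$. Since $c$
moves $p_q$, so does $c_{\sigma_q}$, and this property determines $\sigma_q$.

Suppose that $q$ and $q+e_i$ are both active. Then $p_q$ is hyperbolic for
$z_{\sigma_{q+e_i}}^{(i)}$ and is moved by $c_{\sigma_q}$. These two maps do not commute,
so by (R2) the pair $(\sigma_q,\sigma_{q+e_i})$ is $i$-allowed.

Next we show that activity spreads. Let $q$ be active. By (R3), we have
$c^{(i)}(p_q)=c(p_q)\ne p_q$, so $c$ moves $p_{q+e_i}$. The map $z^{(i)}$ fixes $p_q$, so
$z$ fixes $p_{q+e_i}$. Now apply (R4) with $\sigma=\sigma_q$. It shows that $q+e_2$ is
active, with $x(q+e_2)=x(q)/2$. If $\sigma_q$ is low, it also shows that $q+e_1$ is
active, with
\begin{equation}\label{halve}
x(q+e_1)=x(q)/\kappa(\sigma_q).
\end{equation}
In that case $\sigma_{q+e_1}$ is low too, since the pair $(\sigma_q,\sigma_{q+e_1})$ is
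$1$-allowed.

The origin is active. Indeed, by (R5) we have $z(p)=p$ and $c(p)=b(p)\ne p$, and by (R6)
we have $Dz(p)=Da(p)=2$. Moreover, (R5) shows that $\sigma_0$ is low. By induction along
the bottom row, and then along each column, all of $\N^2$ is active. Thus
$q\mapsto\sigma_q$ is a tiling.

Finally, $t_1(p)\ne p$. Otherwise $p$ would be hyperbolic for $a^{(1)}$, and $b$ would
fix it by (R6). Hence the points $p_{ne_1}$ are distinct fixed points of $z$, and Claim 2
gives $x(ne_1)\to0$. By (\ref{halve}), this forces $\kappa(\sigma_{ne_1})=2$ for
infinitely many $n$. \fin

\subsection{From a tiling to an action}

\claim{7}{If there is a recurrent tiling, then $\Gamma$ acts by $C^1$ diffeomorphisms of
$[0,1]$ with $b\ne\id$.}

\pf Let $q\mapsto\sigma_q$ be a recurrent tiling. For $q\in\N^2$, put
$$x(q)=\frac{\log2}{2^{q_2}\prod_{0\le n<q_1}\kappa(\sigma_{ne_1})}.$$
By recurrence, $x(q)\to0$ as $q\to\infty$.

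We first act on $\Z^2\times\R$. Let $t_i(q,\zeta)=(q+e_i,\zeta)$. The other generators
preserve each line $\{q\}\times\R$, and are the identity on it except in the following
cases.

\smallskip

\noindent -- For $q=0$, we let $a(\zeta)=2\zeta$ and $b(\zeta)=\zeta+1$.

\noindent -- For $q\in\N^2$ and $\sigma=\sigma_q$, we let
$z_\sigma(\zeta)=e^{x(q)}\zeta$ and $c_\sigma(\zeta)=\zeta+1$.

\smallskip

\noindent The map $g^{(i)}$ acts on the line $q$ as $g$ does on the line $q+e_i$. The
relations $t_1t_2=t_2t_1$ and $aba^{-1}=b^2$ are clear. Homotheties commute, which gives
(R1) and the first relation in (R5). In each of the remaining relations, on every line
one of the two elements is the identity. For (R2), this holds because we have a tiling.
For (R3), it holds because $c^{-1}c^{(i)}$ is trivial over $\N^2$ and $z$ is trivial
elsewhere. For (R4), it follows from the definition of $x$. For (R5) and (R6), one only
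has to look at the line $q=0$.

We now transfer this action to the interval. Choose open intervals $I_q\subset[0,1]$,
arranged in the lexicographic order of $\Z^2$, whose lengths $\ell_q$ are proportional to
$(1+|q|^2)^{-2}$ and add up to $1$. Their union has countable complement. Let
$Y_q:\R\to I_q$ be the diffeomorphism with
$$DY_q(u)=\frac{1}{\ell_q^{-2}+\pi^2u^2},$$
which exists because this function has integral $\ell_q$. Let $h_q$ be the homothety
$\zeta\mapsto\zeta/(1+|q|)$. If $g\in\Gamma$ sends the line $q$ to the line $q'$ by the
affine map $g_q$, we let $g$ act on $I_q$ as
$$Y_{q'}\circ\Theta(h_{q'}\,g_q\,h_q^{-1})\circ Y_q^{-1}.$$
Translations of $\Z^2$ preserve the lexicographic order, so this extends to an action by
homeomorphisms of $[0,1]$. In this action $b\ne\id$.

Let $g$ be a generator, and write $\phi_q=\Theta(h_{q'}g_qh_q^{-1})$. On $I_q$ we have
$$Dg(Y_q(u))=D\phi_q(u)\;\frac{\ell_q^{-2}+\pi^2u^2}{\ell_{q'}^{-2}+\pi^2\phi_q(u)^2}.$$
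Since $\phi_q$ is the identity off $[0,1]$, this tends to $1$ at both ends of $I_q$.

As $q\to\infty$, we have $\ell_{q'}/\ell_q\to1$, and $h_{q'}g_qh_q^{-1}$ tends to the
identity. Indeed, for $t_i$ it is a homothety of ratio $(1+|q|)/(1+|q+e_i|)$. For
$z_\sigma$ it is a homothety of ratio $1$ or $e^{x(q)}$. For $c_\sigma$ it is a
translation by $0$ or $1/(1+|q|)$. For $a$ and $b$ it is trivial when $q\ne0$. Therefore
$\phi_q\to\id$ in the $C^1$ topology, and $\sup_{I_q}|Dg-1|\to0$.

It follows that $Dg$, extended by $1$ on the countable complement of $\bigcup I_q$, is a
positive continuous function on $[0,1]$. Hence $g$ is a $C^1$ diffeomorphism. \fin

Claims 6 and 7, together with Harel's theorem, prove Theorem C.

\begin{small}
\begin{thebibliography}{99}

\bibitem{BK} M. G. Benli and B. Kaya. Descriptive complexity of subsets of the space of
finitely generated groups. {\em Expo. Math.} {\bf 40} (2022).

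\bibitem{BLT} C. Bonatti, Y. Lodha and M. Triestino. Hyperbolicity as an obstruction to
smoothability for one-dimensional actions. {\em Geom. Topol.} {\bf 23} (2019), 1841--1876.

\bibitem{BMNR} C. Bonatti, I. Monteverde, A. Navas and C. Rivas. Rigidity for $C^1$
actions on the interval arising from hyperbolicity I: solvable groups. {\em Math. Z.}
{\bf 286} (2017), 919--949.

\bibitem{Ca} D. Calegari. Nonsmoothable, locally indicable group actions on the interval.
{\em Algebr. Geom. Topol.} {\bf 8} (2008), 609--613.

\bibitem{CC} J. Cantwell and L. Conlon. An interesting class of $C^1$ foliations.
{\em Topology Appl.} {\bf 126} (2002), 281--297.

\bibitem{FF} B. Farb and J. Franks. Groups of homeomorphisms of one-manifolds III:
nilpotent subgroups. {\em Ergodic Theory Dynam. Systems} {\bf 23} (2003), 1467--1484.

\bibitem{GR} F. G\'omez and C. Rivas. Smooth actions of Baumslag--Solitar groups on the
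interval. Preprint (2026), arXiv:2611.13171.

\bibitem{GL} N. Guelman and I. Liousse. $C^1$-actions of Baumslag--Solitar groups on
$S^1$. {\em Algebr. Geom. Topol.} {\bf 11} (2011), 1701--1707.

\bibitem{Hall} P. Hall. Finiteness conditions for soluble groups. {\em Proc. London Math.
Soc.} {\bf 4} (1954), 419--436.

\bibitem{Ha} D. Harel. Recurring dominoes: making the highly undecidable highly
understandable. {\em Ann. Discrete Math.} {\bf 24} (1985), 51--72.

\bibitem{Ke} A. S. Kechris. {\em Classical Descriptive Set Theory.} Graduate Texts in
Mathematics {\bf 156}, Springer (1995).

\bibitem{KK} S.-h. Kim and T. Koberda. Diffeomorphism groups of critical regularity.
{\em Invent. Math.} {\bf 221} (2020), 421--501.

\bibitem{KKR} S.-h. Kim, T. Koberda and C. Rivas. Direct products, overlapping actions,
and critical regularity. {\em J. Mod. Dyn.} {\bf 17} (2021), 285--304.

\bibitem{KMST} S.-h. Kim, N. Matte Bon, M. de la Salle and M. Triestino. Subexponential
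growth and $C^1$ actions on one-manifolds. Preprint (2024).

\bibitem{Na} A. Navas. A finitely generated, locally indicable group with no faithful
action by $C^1$ diffeomorphisms of the interval. {\em Geom. Topol.} {\bf 14} (2010),
573--584.

\bibitem{book} A. Navas. {\em Groups of Circle Diffeomorphisms.} Chicago Lectures in
Mathematics, University of Chicago Press (2011).

\bibitem{Pi} D. Pixton. Nonsmoothable, unstable group actions. {\em Trans. Amer. Math.
Soc.} {\bf 229} (1977), 259--268.

\bibitem{Th} W. Thurston. A generalization of the Reeb stability theorem. {\em Topology}
{\bf 13} (1974), 347--352.

\bibitem{Ts} T. Tsuboi. $\Gamma_1$-structures avec une seule feuille. {\em Ast\'erisque}
{\bf 116} (1984), 222--234.

\bibitem{WW} P. Wesolek and J. Williams. Chain conditions, elementary amenable groups, and
descriptive set theory. {\em Groups Geom. Dyn.} {\bf 11} (2017), 649--684.

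\end{thebibliography}
\end{small}

\end{document}
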